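# Calderón's conjecture by a heat flow

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For Schwartz functions $f_1,f_2$ on the line and a real parameter $\alpha$, the bilinear Hilbert transform is

$$H_\alpha(f_1,f_2)(x):=\text{p.v.}\int f_1(x-y)f_2(x+\alpha y)\,\frac{dy}{y}. \tag{1}$$

This paper gives a short proof of the following theorem of Lacey and Thiele [11], [12]. The case $p_1=2$, $p_2=\infty$ is Calderón's conjecture.

THEOREM 1. *Suppose that $\alpha\in\mathbb R\setminus\{0,-1\}$ and*

$$1<p_1,p_2\le\infty,\qquad \frac1p:=\frac1{p_1}+\frac1{p_2},\qquad \frac23<p<\infty. \tag{2}$$

*Then all $f_1,f_2\in\mathcal S(\mathbb R)$ satisfy*

$$\|H_\alpha(f_1,f_2)\|_p\le C_{\alpha,p_1,p_2}\|f_1\|_{p_1}\|f_2\|_{p_2}. \tag{3}$$

The original proof discretizes the operator, sorts the resulting tiles into trees, estimates each tree, and counts the trees by almost orthogonality. It was streamlined by Muscalu, Tao and Thiele [13]. Do and Thiele [5] recast it in terms of outer measures, and Di Plinio and Ou [4] reached the full range in that setting by a multi-frequency Calderón–Zygmund decomposition. Culiuc, Di Plinio and Ou [3] obtained sparse bounds. All of these proofs select trees or tents in the phase plane. So does the recent work [7] on the weak type at $p=\frac23$, an endpoint which is not treated here.

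Our proof has no discretization, no selection of trees, no almost orthogonality lemma, no Calderón–Zygmund decomposition and no multilinear interpolation. We write the dual form of $H_\alpha$ as the integral of a $3\times3$ Wronskian of Gaussian wave packet transforms. This determinant vanishes to second order when the three inputs share a common frequency. The squared distance from that situation is the dissipation term in an exact differential identity for a convex energy. One integration by parts therefore controls the determinant.

Only two results are quoted:

- the Hausdorff–Young inequality, $\|\hat f\|_{r'}\le C\|f\|_r$ for $1<r<2$;
- the Hardy–Littlewood maximal theorem, $\|M_rf\|_s\le C_{r,s}\|f\|_s$ for $1\le r<s<\infty$, where $M_rf(x):=\sup_{I\ni x}\big(|I|^{-1}\int_I|f|^r\big)^{1/r}$ and $I$ runs over compact intervals.

The closest earlier work is OpenAI's $L^3$ estimate for the triangular Hilbert transform [14], which implies the case $p_1=p_2=3$ of Theorem 1 (see [10] for the relation between the two operators). We take from it the plan of dominating a cubic expression by the energy lost as Gaussian windows widen. There the energy is the trace of a power of a matrix. It has predecessors in the telescoping arguments of Kovač [9] and Durcik [6].

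Other ingredients also have antecedents. Convex functions of heat extensions appear in the Bellman function method, for instance in [15]. Monotone Gaussian flows are known for the sharp Hausdorff–Young inequality [8], [16]. Our use of the last identity in (23) is in the spirit of Carlen's identity for the coherent state transform [1]. Section 4 is a smooth version of the decomposition along level sets from the theory of tent spaces [2], and testing against a negative power of a maximal function is a familiar device of weighted theory. What appears to be new is the Wronskian representation, together with a scalar energy that controls it in the whole range (2).

## 2. Remarks on the exponents

Put $\beta_1:=1/p_1$, $\beta_2:=1/p_2$ and $\beta_3:=1-1/p$. By (2),

$$\beta_1+\beta_2+\beta_3=1,\qquad -\tfrac12<\beta_j<1\quad(j=1,2,3).$$

The next lemma is the only place where $p>\frac23$ is used.

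LEMMA 1. *There are $q_1,q_2,q_3\in(2,\infty)$ with $\sum_j1/q_j=1$ whose dual exponents $r_j:=q_j'$ satisfy $\beta_j<1/r_j$.*

*Proof.* Let $\gamma_j:=\min(\frac12,1-\beta_j)>0$ and $\gamma:=\gamma_1+\gamma_2+\gamma_3$. If two of the $\gamma_j$ equal $\frac12$, then $\gamma>1$. Otherwise two indices $k,l$ satisfy $\gamma_k+\gamma_l=2-\beta_k-\beta_l=1+\beta_j$, where $j$ is the third index. Then $\gamma=\min(\frac32+\beta_j,2)>1$ as well. Take $1/q_j:=\gamma_j/\gamma<\gamma_j$. ∎

We fix these exponents. Let $\mathcal J:=\{j:\beta_j>0\}$, which is not empty. For $j\in\mathcal J$ we write $p_j=1/\beta_j$, so that $r_j<p_j<\infty$.

Constants $C$ depend only on $\alpha,p_1,p_2$. Throughout, $f=(f_1,f_2,f_3)$ is a triple of Schwartz functions, none of which vanishes identically.

## 3. Representation of $H_\alpha$ by a Wronskian

Normalize the Fourier transform by $v(x)=\int\hat v(\zeta)e^{i\zeta x}\,d\zeta$. Put

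$$a=(a_1,a_2,a_3):=(\alpha,\,1,\,-1-\alpha).$$

No $a_j$ is zero, by the assumption on $\alpha$. For a parameter $\xi\in\mathbb R$ let

$$L_j:=\frac1{ia_j}\partial_x-\xi,$$

which is the Fourier multiplier with symbol $\zeta/a_j-\xi$. Let $L$ act on $\mathbb C^3$-valued functions by applying $L_j$ to the $j$-th component. For $t>0$ define

$$V:=e^{-2tL^2}f,\qquad W:=\det(V,LV,L^2V),\qquad B(x,t):=t\int|W(x,\xi,t)|\,d\xi. \tag{4}$$

Thus $W$ is trilinear in $f_1,f_2,f_3$. Up to the factor $(4t)^{-3}$, it is the Wronskian of $V_1,V_2,V_3$ in the variable $\xi$.

The function $\hat f_j(\zeta)e^{-t(\zeta/a_j-\xi)^2}$ is Schwartz in $(\zeta,\xi)$. Hence $e^{-tL^2}f$ and its $t$-derivatives are Schwartz in $(x,\xi)$, locally uniformly in $t>0$. This justifies the differentiations and integrations by parts below.

LEMMA 2. *We have*

$$\Big|\int H_\alpha(f_1,f_2)f_3\,dx\Big|\le C\int_0^\infty\!\!\int B\,dx\,dt. \tag{5}$$

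*Proof.* By Fourier inversion,

$$H_\alpha(f_1,f_2)(x)=i\pi\iint\operatorname{sgn}(\alpha\zeta_2-\zeta_1)\hat f_1(\zeta_1)\hat f_2(\zeta_2)e^{i(\zeta_1+\zeta_2)x}\,d\zeta_1d\zeta_2. \tag{6}$$

In particular, this function is bounded and continuous. With $\nu_j:=\zeta_j/a_j-\xi$, Vandermonde's formula gives

$$W=\int_{\mathbb R^3}(\nu_1-\nu_2)(\nu_2-\nu_3)(\nu_3-\nu_1)\prod_je^{-2t\nu_j^2}\hat f_j(\zeta_j)e^{i\zeta_jx}\,d\zeta.$$

Integration in $x$ restricts $\zeta$ to the plane $\zeta_1+\zeta_2+\zeta_3=0$. On this plane

$$(\nu_2-\nu_3,\ \nu_3-\nu_1,\ \nu_1-\nu_2)=\mu a,\qquad \mu:=\frac{\alpha\zeta_2-\zeta_1}{\alpha(1+\alpha)}.$$

Consequently $\sum_j\nu_j^2=\frac13(\sum_j\nu_j)^2+\frac13|a|^2\mu^2$. Evaluating the Gaussian integral in $\xi$, we find

$$t\iint W\,dx\,d\xi=b\iint\sqrt t\,\mu^3e^{-2t|a|^2\mu^2/3}\hat f_1(\zeta_1)\hat f_2(\zeta_2)\hat f_3(-\zeta_1-\zeta_2)\,d\zeta_1d\zeta_2$$

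with a constant $b=b(\alpha)\neq0$. By scaling, $\int_0^\infty\sqrt t\,\mu^3e^{-2t|a|^2\mu^2/3}\,dt$ is a fixed positive multiple of $\operatorname{sgn}\mu$. By Fubini's theorem and (6), the integral of the last display over $t>0$ is therefore a fixed nonzero multiple of $\int H_\alpha(f_1,f_2)f_3$. ∎

The following estimate treats all exponents at once.

PROPOSITION 1. *Let*

$$G:=\sum_{j\in\mathcal J}(M_{r_j}f_j)^{p_j},$$

*and suppose that $|f_j|\le G^{\beta_j}$ for each $j\notin\mathcal J$. Then*

$$\int_0^\infty\!\!\int B\,dx\,dt\le C\int G\,dx. \tag{7}$$

We deduce Theorem 1 from this. Normalize $\|f_1\|_{p_1}=\|f_2\|_{p_2}=1$ and write $T:=H_\alpha(f_1,f_2)$. If $p_1$ or $p_2$ is infinite, the hypothesis of Proposition 1 for that index reads $|f_j|\le1$ and is satisfied.

Suppose that $p>1$. Then $3\in\mathcal J$ and $p_3=p'$. If $\|f_3\|_{p_3}=1$, the maximal theorem gives $\int G\le C$. Hence $|\int Tf_3|\le C$ by (5) and (7), and (3) follows by duality.

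Suppose that $p\le1$. Then $G$ does not involve $f_3$, and again $\int G\le C$. The function $G$ is positive. It is continuous, because each $|f_j|^{r_j}$ is bounded and uniformly continuous. Taking the supremum in (5) and (7) over all $f_3\in C_c^\infty(\mathbb R)$ with $|f_3|\le G^{1-1/p}$, we obtain $\int|T|\,G^{1-1/p}\le C$. By Hölder's inequality,

$$\int|T|^p\le\Big(\int|T|\,G^{1-1/p}\Big)^{p}\Big(\int G\Big)^{1-p}\le C.$$

Theorem 1 is thus reduced to Proposition 1.

## 4. Reduction to a local statement

Define the local averages

$$A_j(x,t):=\Big(\int|f_j(x+\sqrt t\,y)|^{r_j}e^{-|y|}\,dy\Big)^{1/r_j}.$$

By a *cutoff* we mean a real Lipschitz function $\chi(x,t)$ with compact support in $\mathbb R\times(0,\infty)$. Subscripts $x,\xi,t$ denote partial derivatives, and we put

$$[\chi]:=|\chi\chi_t|+\chi_x^2.$$

PROPOSITION 2. *For every triple $f$ and every cutoff $\chi$,*

$$\iint\chi^2B\,dx\,dt\le C\iint[\chi]\sum_{j=1}^3A_j^{q_j}\,dx\,dt. \tag{8}$$

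We prove Proposition 1 by applying this to a partition of unity adapted to $G$. For a compact interval $I$ let

$$\Gamma(I):=\sum_{j\in\mathcal J}\ \sup_{J\supset I}\Big(\frac1{|J|}\int_J|f_j|^{r_j}\Big)^{p_j/r_j},$$

where $J$ runs over compact intervals. Then $0<\Gamma(I)\le G(y)$ for all $y\in I$. With $N:=\max_{j\in\mathcal J}p_j/r_j$ we have

$$\Gamma(I')\le\Gamma(I)\le(|I'|/|I|)^N\,\Gamma(I')\qquad\text{whenever }I\subset I'. \tag{9}$$

The second inequality holds because, for $J\supset I$, the interval $J\cup I'$ has length at most $|J|+|I'|-|I|\le|J||I'|/|I|$. Define

$$u(x,t):=\log_2\Gamma\big([x-\sqrt t,\,x+\sqrt t]\big).$$

We need two properties of $u$. The first is

$$A_j\le C\,2^{\beta_ju}\qquad(j=1,2,3). \tag{10}$$

For $j\in\mathcal J$ this follows by writing $e^{-|y|}=\int_{|y|}^\infty e^{-z}\,dz$ and enlarging the interval $|y|\le z$ to $|y|\le1+z$. For $j\notin\mathcal J$, apply (9) to the concentric interval that is $1+|y|$ times as long. This gives $G(x+\sqrt t\,y)\ge(1+|y|)^{-N}2^{u(x,t)}$. Since $\beta_j\le0$, the hypothesis of Proposition 1 yields

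$$|f_j(x+\sqrt t\,y)|\le(1+|y|)^{N|\beta_j|}\,2^{\beta_ju(x,t)},$$

and (10) follows.

The second property is that $u$ is locally Lipschitz, nonincreasing in $t$, and

$$u_x^2\le4N|u_t|\qquad\text{almost everywhere.} \tag{11}$$

The Lipschitz property follows from (9) on comparing two nearby intervals with their convex hull. Now use $s=\sqrt t$ as a coordinate. The interval belonging to $(x\pm z,s+z)$ contains the one belonging to $(x,s)$ for $z>0$. So (9) gives $|u_x|\le-u_s\le2N/s$ at every point of differentiability. Since $u_s=2su_t$, this proves (11).

Choose a smooth function $\theta$ with $1_{[-1/2,1/2]}\le\theta\le1_{(-1,1)}$. For $\varepsilon>0$ choose a smooth nondecreasing function $\eta$ which is $0$ for $t\le\varepsilon$ and $1$ for $t\ge2\varepsilon$. Put

$$\chi_k(x,t):=\theta(u(x,t)-k)\,\eta(t),\qquad k\in\mathbb Z.$$

As the $f_j$ are Schwartz functions, $u\to-\infty$ when $|x|+t\to\infty$. Hence each $\chi_k$ is a cutoff. By (11),

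$$[\chi_k]\le C\,(|u_t|+\eta')\,1_{\{|u-k|<1\}}.$$

Fix $x$. Since $u$ is monotone in $t$, the integral of the right side over $t$ is at most $3C$. It vanishes unless $G(x)>2^{k-1}$. Therefore

$$\iint[\chi_k]\,dx\,dt\le C\,|\{G>2^{k-1}\}|. \tag{12}$$

Apply Proposition 2 to $\chi_k$ and the functions $2^{-k\beta_j}f_j$. Their averages $A_j$ are bounded by $C$ on the support of $\chi_k$, by (10). The function $B$ is multiplied by $2^{-k}$, because $\sum_j\beta_j=1$. With (12) we obtain

$$\iint\chi_k^2B\,dx\,dt\le C\,2^k\,|\{G>2^{k-1}\}|.$$

The right sides add up to at most $C\int G$, while $\sum_k\chi_k^2\ge1$ for $t\ge2\varepsilon$. Letting $\varepsilon\to0$ gives (7). It remains to prove Proposition 2.

## 5. The energy

Choose a real number $\sigma$ and an integer $n$ with $1<\sigma<q_j/2<n$ for all $j$. Define

$$\varphi(\rho):=\rho^n(1+\rho)^{\sigma-n},\qquad\rho\ge0.$$

This function is smooth, increasing, and at most $\min(\rho^\sigma,\rho^n)$. Fix the constants

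$$c:=\sigma-1,\qquad K:=2\max_j|a_j|^{-1},\qquad\kappa:=(n^2K/c)^2.$$

Note that $\kappa>a_j^{-2}$ for all $j$. Let $g_t(x):=(4\pi t)^{-1/2}e^{-x^2/4t}$, and let $P$ denote convolution in $x$ with $g_{\kappa t}$.

We now define functions of $(x,\xi,t)$:

$$U:=e^{-tL^2}f,\qquad\rho_j:=P|U_j|^2,\qquad\rho:=\rho_1+\rho_2+\rho_3,\qquad\delta:=\min_{\lambda\in\mathbb R}P|(L-\lambda)U|^2. \tag{13}$$

The minimum is taken separately at each point, and $\lambda$ is a constant as far as $L$ and $P$ are concerned. Each $\rho_j$ is strictly positive, since $U_j(\cdot,\xi,t)$ does not vanish identically.

The energy density is $\sqrt t\,\varphi(\rho)$. The quantity $\delta$ measures how far the inputs are from sharing a frequency: it would vanish for $f_j=c_je^{ia_j\omega x}$. The main step of the proof says that the energy controls $\delta$.

PROPOSITION 3. *For every triple $f$ and every cutoff $\chi$,*

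$$\iiint\chi^2\,\frac{\varphi(\rho)}{\rho}\,\delta\,\sqrt t\,d\xi\,dx\,dt\le C\iiint[\chi]\,\varphi(\rho)\sqrt t\,d\xi\,dx\,dt. \tag{14}$$

Two estimates at a fixed scale connect (14) with (8).

LEMMA 3. *At every point, $\sqrt t\,|W|\le C\rho^{1/2}\delta$.*

LEMMA 4. *For all $x$, $t$ and $j$, we have $\sqrt t\int\rho_j^{q_j/2}\,d\xi\le CA_j(x,t)^{q_j}$.*

Proposition 3 is proved in Section 6 and the lemmas in Section 7. Assuming them, we prove Proposition 2.

For $\tau>0$ replace each $f_j$ by $\tau^{-1/q_j}f_j$. Since $\sum_j1/q_j=1$, this replaces $W$ by $W/\tau$. It replaces $\rho$ by

$$\rho^{(\tau)}:=\sum_j\tau^{-2/q_j}\rho_j.$$

On $[\frac12,1]$ we have $\rho^{1/2}\le C\varphi(\rho)/\rho$. So Lemma 3 and Proposition 3, applied to the new triple, give

$$\frac1\tau\iiint\chi^2\,1_{[1/2,1]}(\rho^{(\tau)})\,t|W|\,d\xi\,dx\,dt\le C\iiint[\chi]\,\varphi(\rho^{(\tau)})\sqrt t\,d\xi\,dx\,dt. \tag{15}$$

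We integrate this over $\tau>0$. At each point $(x,\xi,t)$ there is a $\tau_0$ with $\rho^{(\tau_0)}=1$. Since $q_j>2$, we have $\frac12\le\rho^{(\tau)}\le1$ for $\tau_0\le\tau\le2\tau_0$. Hence

$$\int_0^\infty1_{[1/2,1]}(\rho^{(\tau)})\,\frac{d\tau}\tau\ge\log2. \tag{16}$$

On the other side,

$$\int_0^\infty\varphi(\rho^{(\tau)})\,d\tau\le\sum_j\int_0^\infty\varphi(3\tau^{-2/q_j}\rho_j)\,d\tau=\sum_j\rho_j^{q_j/2}\int_0^\infty\varphi(3\tau^{-2/q_j})\,d\tau. \tag{17}$$

The last integrals converge because $2\sigma<q_j<2n$. Combining (15), (16) and (17) with Lemma 4 gives (8).

## 6. Estimating the dissipation

This section proves Proposition 3.

*Step* 1. We begin with the convexity of $\varphi$. Let

$$\ell:=\frac{\rho\varphi'}{\varphi}=\sigma+\frac{n-\sigma}{1+\rho}.$$

Then $\sigma\le\ell\le n$, $\ 0\le-\rho\ell'\le\ell-\sigma$, and $\rho^2\varphi''/\varphi=\ell(\ell-1)+\rho\ell'$. It follows that

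$$c\varphi\le\rho\varphi'-\varphi,\qquad 0\le\rho\varphi'\le n\varphi,\qquad c\varphi\le\rho^2\varphi''\le n^2\varphi. \tag{18}$$

Put $h:=\varphi/\rho$ and $\psi:=\varphi'-h/2$. Both are smooth on $[0,\infty)$. We have $\rho h'=\varphi'-h$, and (18) gives

$$|\rho\psi|\le n\varphi,\qquad|\rho^2\psi'|\le n^2\varphi. \tag{19}$$

*Step* 2. Next we differentiate $\rho$. Write $v\cdot w=\sum_jv_jw_j$ and introduce

$$Q:=P|LU|^2,\qquad S:=P\operatorname{Re}(LU\cdot\overline U),\qquad R:=P\sum_ja_j^{-2}|U_j|^2.$$

The expression minimized in (13) is $Q-2\lambda S+\lambda^2\rho$, so

$$\delta=Q-S^2/\rho. \tag{20}$$

For scalar functions $v,w$, the product rule reads

$$\partial_x(v\overline w)=ia_j\big((L_jv)\overline w-v\,\overline{L_jw}\big).$$

Using it once gives $\partial_x|U_j|^2=-2a_j\operatorname{Im}\big(((L_j-\lambda)U_j)\overline{U_j}\big)$ for every real $\lambda$. Apply $P$, use the Cauchy–Schwarz inequality, and minimize over $\lambda$. The result is

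$$|R_x|\le K\sqrt{\rho\delta}. \tag{21}$$

Using the product rule twice gives $\partial_x^2|U_j|^2=2a_j^2\big(|L_jU_j|^2-\operatorname{Re}((L_j^2U_j)\overline{U_j})\big)$, and hence

$$2P\operatorname{Re}(L^2U\cdot\overline U)=2Q-R_{xx}. \tag{22}$$

From $U=e^{-tL^2}f$ we get

$$U_t=-L^2U,\qquad U_\xi=2tLU,\qquad(LU)_\xi=2tL^2U-U.$$

Also $\partial_tg_{\kappa t}=\kappa\,\partial_x^2g_{\kappa t}$. Together with (22), these formulas yield

$$\rho_t=\kappa\rho_{xx}+R_{xx}-2Q,\qquad\rho_\xi=4tS,\qquad S_\xi=4tQ-tR_{xx}-\rho. \tag{23}$$

*Step* 3. We derive the energy identity. From now on $\varphi,h,\psi$ and their derivatives are evaluated at $\rho$. The first and third identities in (23) give

$$\begin{aligned}
t^{-1/2}\partial_t(t^{1/2}\varphi)&=\varphi'\rho_t+h\,\frac\rho{2t}\\
&=\varphi'\,(\kappa\rho_{xx}+R_{xx}-2Q)+h\Big(2Q-\frac12R_{xx}-\frac{S_\xi}{2t}\Big).
\end{aligned}$$

By the second identity,

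$$-\frac{hS_\xi}{2t}=-\frac{(hS)_\xi}{2t}+2h'S^2=-\frac{(hS)_\xi}{2t}+2(\varphi'-h)\frac{S^2}\rho.$$

In view of (20), we arrive at

$$t^{-1/2}\partial_t(t^{1/2}\varphi)=\kappa\varphi'\rho_{xx}+\psi R_{xx}-2(\varphi'-h)\,\delta-\frac{(hS)_\xi}{2t}. \tag{24}$$

*Step* 4. Multiply (24) by $\chi^2\sqrt t$ and integrate in all three variables. The last term contributes nothing, since $\chi$ is independent of $\xi$. Integrating by parts in $t$ on the left and in $x$ on the right, we obtain

$$\iiint D\,\sqrt t\,d\xi\,dx\,dt=2\iiint\chi\chi_t\,\varphi\,\sqrt t\,d\xi\,dx\,dt, \tag{25}$$

where

$$D:=\chi^2\big(\kappa\varphi''\rho_x^2+\psi'\rho_xR_x+2(\varphi'-h)\delta\big)+2\chi\chi_x\big(\kappa\varphi'\rho_x+\psi R_x\big).$$

Put $X:=|\chi\rho_x|/\rho$ and $Y:=|\chi|\sqrt{\delta/\rho}$. By (18), (19) and (21),

$$D/\varphi\ \ge\ c\kappa X^2-n^2KXY+2cY^2-2n|\chi_x|\,(\kappa X+KY).$$

The constant $\kappa$ was chosen so that $n^2KXY=c\sqrt\kappa\,XY\le\frac c2(\kappa X^2+Y^2)$. Similarly,

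$$2n|\chi_x|\,(\kappa X+KY)\le\tfrac c2(\kappa X^2+Y^2)+C\chi_x^2.$$

Therefore

$$D\ \ge\ \varphi\,(cY^2-C\chi_x^2)=c\,\chi^2\,\frac\varphi\rho\,\delta-C\chi_x^2\,\varphi.$$

Inserting this in (25) proves (14).

## 7. Estimates on a single scale

Both lemmas rest on the fact that $e^{-tL_j^2}$ and $L_je^{-tL_j^2}$ are the convolutions with

$$e^{ia_j\xi x}g_{t/a_j^2}(x)\qquad\text{and}\qquad(ia_j)^{-1}e^{ia_j\xi x}g'_{t/a_j^2}(x), \tag{26}$$

respectively.

*Proof of Lemma* 3. Since $\kappa>a_j^{-2}$, the moduli of the kernels (26) are at most $Cg_{\kappa t}$ and $Ct^{-1/2}g_{\kappa t}$. By the Cauchy–Schwarz inequality, every $\mathbb C^3$-valued Schwartz function $v$ satisfies

$$|e^{-tL^2}v|+\sqrt t\,|Le^{-tL^2}v|\le C\,(P|v|^2)^{1/2}. \tag{27}$$

Fix $(x,\xi,t)$ and let $\lambda$ attain the minimum in (13) at this point. We have $V=e^{-tL^2}U$, so column operations give

$$\begin{aligned}
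W&=\det\big(V,\ LV-\lambda V,\ L^2V-\lambda LV\big)\\
&=\det\big(e^{-tL^2}U,\ \ e^{-tL^2}(L-\lambda)U,\ \ Le^{-tL^2}(L-\lambda)U\big).
\end{aligned}$$

By (27), the three columns have lengths at most $C\rho^{1/2}$, $C\delta^{1/2}$ and $Ct^{-1/2}\delta^{1/2}$ at the given point. The determinant is bounded by their product. ∎

*Proof of Lemma* 4. By (26),

$$U_j(x,\xi,t)=\int f_j(x+\sqrt t\,y)\,g_{1/a_j^2}(y)\,e^{-ia_j\sqrt t\,\xi y}\,dy.$$

Since $g_{1/a_j^2}(y)^{r_j}\le Ce^{-|y|}$, the Hausdorff–Young inequality gives

$$\sqrt t\int|U_j(x,\xi,t)|^{q_j}\,d\xi\le CA_j(x,t)^{q_j}.$$

Jensen's inequality gives $\rho_j^{q_j/2}\le P|U_j|^{q_j}$. Finally, the definition of $A_j$ shows that $A_j(x+\sqrt t\,z,t)^{r_j}\le e^{|z|}A_j(x,t)^{r_j}$. Hence

$$\sqrt t\int\rho_j^{q_j/2}\,d\xi\le CA_j(x,t)^{q_j}\int g_\kappa(z)\,e^{|z|q_j/r_j}\,dz\le CA_j(x,t)^{q_j}.\qquad∎$$

With these two lemmas the proof of Proposition 2, and so of Theorem 1, is complete.

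## References

[1] E. A. Carlen, Some integral identities and inequalities for entire functions and their application to the coherent state transform, *J. Funct. Anal.* **97** (1991), 231–249.

[2] R. R. Coifman, Y. Meyer and E. M. Stein, Some new function spaces and their applications to harmonic analysis, *J. Funct. Anal.* **62** (1985), 304–335.

[3] A. Culiuc, F. Di Plinio and Y. Ou, Domination of multilinear singular integrals by positive sparse forms, *J. London Math. Soc.* **98** (2018), 369–392.

[4] F. Di Plinio and Y. Ou, A modulation invariant Carleson embedding theorem outside local $L^2$, *J. Anal. Math.* **135** (2018), 675–711.

[5] Y. Do and C. Thiele, $L^p$ theory for outer measures and two themes of Lennart Carleson united, *Bull. Amer. Math. Soc.* **52** (2015), 249–296.

[6] P. Durcik, An $L^4$ estimate for a singular entangled quadrilinear form, *Math. Res. Lett.* **22** (2015), 1317–1332.

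[7] B. Hu, Weak $L^{2/3}$ bounds for the bilinear Hilbert transform, arXiv:2611.13598.

[8] P. Ivanisvili and A. Volberg, From discrete flow of Beckner to continuous flow of Janson in complex hypercontractivity, arXiv:1709.08095.

[9] V. Kovač, Boundedness of the twisted paraproduct, *Rev. Mat. Iberoam.* **28** (2012), 1143–1164.

[10] V. Kovač, C. Thiele and P. Zorin-Kranich, Dyadic triangular Hilbert transform of two general functions and one not too general function, *Forum Math. Sigma* **3** (2015), e25.

[11] M. Lacey and C. Thiele, $L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$, *Ann. of Math.* **146** (1997), 693–724.

[12] M. Lacey and C. Thiele, On Calderón's conjecture, *Ann. of Math.* **149** (1999), 475–496.

[13] C. Muscalu, T. Tao and C. Thiele, Multi-linear operators given by singular multipliers, *J. Amer. Math. Soc.* **15** (2002), 469–496.

[14] OpenAI, The maximal triangular Hilbert transform at the symmetric point, preprint, September 2026, github.com/openai/math.

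[15] S. Petermichl and A. Volberg, Heating of the Ahlfors–Beurling operator: weakly quasiregular maps on the plane are quasiregular, *Duke Math. J.* **112** (2002), 281–305.

[16] H. Qiu and X. Xiong, Noncommutative sharp Hausdorff–Young inequality, arXiv:2609.10424.
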